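\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Specification and Brownian trees in hyperbolic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a unimodular nonamenable hyperbolic transitive graph, choose uniformly a connected set of $n$ vertices containing a given vertex. We prove that after rescaling by $\sqrt n$ it converges to the Brownian continuum random tree, in both the ambient and the intrinsic metric, and that the number of such sets is asymptotic to $Cn^{-3/2}\lambda^n$. This confirms a conjecture of Benjamini for these graphs, which include the regular hyperbolic lattices and all Cayley graphs of non-elementary hyperbolic groups. The same conclusions hold for every Cayley graph of a finitely generated acylindrically hyperbolic group. The proof is a branching version of Climenhaga's construction of towers from specification.
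\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $G$ be an infinite, connected, locally finite graph with vertex set $V$ and graph distance $d$. Let $\Gamma$ be a group of automorphisms that is transitive on $V$, and fix $o\in V$. An \defn{animal} is a finite nonempty set $A\subset V$ that induces a connected subgraph. It carries the \defn{ambient metric} $d$ and the \defn{intrinsic metric} $d_A$ of that subgraph. Write $a_n$ for the number of animals with $n$ vertices that contain $o$, and $A_n$ for a uniformly chosen one. Animals are the standard lattice model of branched polymers, and the basic problems are to find the asymptotics of $a_n$ and the large-scale shape of $A_n$.

The graph is \defn{nonamenable} if there is $\iota>0$ such that every finite $A\subset V$ has at least $\iota\,\#A$ neighbours outside $A$. The group $\Gamma$ is \defn{unimodular} if
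\begin{equation}\label{eqn:mtp}
\sum_{x\in V}f(o,x)=\sum_{x\in V}f(x,o)
\end{equation}
for every $f\colon V^2\to[0,\infty]$ that is invariant under the diagonal action. This holds whenever vertex stabilisers are finite, so in particular for a group acting on its Cayley graph.

Given a pseudometric $\rho$ on $V$, put $(x|y)_p:=\frac12(\rho(p,x)+\rho(p,y)-\rho(x,y))$. We call $\rho$ \defn{$\delta$-hyperbolic} if
\begin{equation}\label{eqn:hyp}
(x|y)_p\geq\min\{(x|x')_p,(x'|y)_p\}-\delta\quad\text{for all }p,x,x',y\in V.
\end{equation}
On a first reading one may take $\rho=d$ throughout.

\begin{theorem}\label{thm:main}
Let $G$ be nonamenable and $\Gamma$ unimodular. Suppose there are $\delta\geq1$ and a $\Gamma$-invariant $\delta$-hyperbolic pseudometric $\rho\leq d$ such that
\begin{enumerate}[leftmargin=*,widest=III,label=\textup{\textbf{[\Roman*{]}}}]
\item\label{spec} for all $x,y,u,t\in V$ there is $\gamma\in\Gamma$ with $d(y,\gamma u)\leq\delta$ and $(x|\gamma t)_y\leq\delta$;
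\item\label{axis} there is an induced path $(v_i)_{i\in\ZZ}$ with $(v_i|v_k)_{v_j}\leq\delta$ for all $i\leq j\leq k$, and with $\rho(v_0,v_i)\to\infty$ as $|i|\to\infty$;
\item\label{acyl} for every $R$ there is $S(R)$ such that whenever $\rho(x,y)\geq S(R)$, the $\Gamma$-orbit of $(x,y)$ contains only finitely many pairs $(x',y')$ with $\rho(x,x')\leq R$ and $\rho(y,y')\leq R$.
\end{enumerate}
Then there are constants $C,\lambda,\kappa,\kappa'>0$ with these properties.
\begin{enumerate}[leftmargin=*,widest=iii,label=\textup{(\roman*)}]
\item\label{count} $a_n\sim Cn^{-3/2}\lambda^n$ as $n\to\infty$.
\item\label{ambient} The space $(A_n,d/(\kappa\sqrt n))$, with root $o$ and the uniform probability measure, converges in distribution to the Brownian continuum random tree in the rooted Gromov--Hausdorff--Prokhorov topology.
\item\label{intrinsic} The same holds for $(A_n,d_{A_n}/(\kappa'\sqrt n))$, and
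\[
n^{-1/2}\max_{x,y\in A_n}\big|d(x,y)/\kappa-d_{A_n}(x,y)/\kappa'\big|\to0\quad\text{in probability}.
\]
\end{enumerate}
\end{theorem}

Condition \ref{spec} is a specification property: any two segments can be joined, across a bounded gap, into one that is almost straight. Condition \ref{axis} supplies a straight line, and \ref{acyl} is a form of acylindricity. The last two are automatic when $\rho=d$.

The strategy comes from Climenhaga \cite{Cli}. Building on Bertrand \cite{Ber}, he showed that in a shift space with non-uniform specification one can cut words at suitable occurrences of a synchronising pattern. The resulting irreducible words can be concatenated freely, the decomposition is unique, and the irreducible words have smaller pressure than the whole language. Approximate gluing is thus upgraded to an exact renewal structure. We do the same for animals, where the renewal process becomes a branching process. A \defn{coloured animal} is an animal in which each vertex is red, blue, white or black. The colours are a technical device, and multiply $a_n$ by $4^n$.

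\begin{theorem}\label{thm:structure}
Under the hypotheses of Theorem \ref{thm:main}, there are countable sets $\BBB_0$ and $\BBB$, whose elements $B$ have an integer weight $w(B)\geq1$ and a number of outlets $\xi(B)\geq0$, such that the following hold.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item Coloured animals with $n$ vertices containing $o$ are in bijection with the labelled plane trees of total weight $n$ in which the root has a label in $\BBB_0$, all other nodes have labels in $\BBB$, and a node labelled $B$ has $\xi(B)$ children.
\item There are $z_c,\tau_c>0$ for which $\PP(B):=z_c^{w(B)}\tau_c^{\xi(B)-1}$ is a probability measure on $\BBB$ with $\EE\xi=1$ and $\EE(\xi^2+w^2)<\infty$.
\end{enumerate}
\end{theorem}

Thus a random animal is exactly a conditioned, decorated, critical Galton--Watson tree. There are two main differences from \cite{Cli}. Our synchronising pattern comes from hyperbolicity rather than from Bertrand's finiteness argument. Also, our analogue of the pressure gap controls only those $B$ that have few outlets. The others are handled by the classical mean-field bound on the susceptibility, which turns out to force both criticality and finite variance.

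\subsubsection*{Structure of the paper}
Earlier work and examples are discussed in \S\S\ref{sec:motivation}--\ref{sec:examples}. Section \ref{sec:defs} contains definitions, and \S\ref{sec:intermediate} states the two results that make up Theorem \ref{thm:structure}. After geometric preparation in \S\ref{sec:prep}, they are proved in \S\S\ref{sec:free}--\ref{sec:critical}. Theorem \ref{thm:main} is deduced in \S\ref{sec:consequences}, and the examples are verified in \S\ref{sec:other}.

\subsection{Motivating questions}\label{sec:motivation}

Benjamini \cite[\S3]{Ben} conjectured that in a hyperbolic lattice, or a nonamenable hyperbolic transitive graph, the scaling limit of $A_n$ is Aldous's Brownian tree \cite{Ald}. On a regular tree this follows from Aldous's theorem on conditioned Galton--Watson trees. When $G$ has one end, however, different branches of an animal can interact at every scale, and no recursive structure is apparent.

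The closest earlier work that we know is by Madras and Wu \cite{MW}. They proved that lattice trees and lattice animals have mean-field critical exponents on regular tessellations of two- and three-dimensional hyperbolic space. Such exponents give the order of growth of generating functions, but not the asymptotics in \ref{count} or a scaling limit. On $\ZZ^k$ with $k$ large, the lace expansion gives mean-field exponents for bond animals and lattice trees \cite{HS90}. For lattice trees it also gives exact asymptotics \cite{HS92} and convergence to integrated super-Brownian excursion \cite{DS}. That method needs a small parameter, whereas Theorem \ref{thm:main} has none. The Brownian tree is also known to be the limit of long Brownian bridges in hyperbolic space \cite{CM}, and of random graphs from subcritical classes \cite{PSW}, where a decomposition into blocks is available from the start.

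\subsection{Hyperbolic graphs and acylindrically hyperbolic groups}\label{sec:examples}

\begin{theorem}\label{thm:examples}
The hypotheses of Theorem \ref{thm:main}, and hence its conclusions, hold in both of the following cases.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item\label{case-hyp} $G$ is nonamenable and Gromov hyperbolic, and $\Gamma$ is unimodular.
\item\label{case-acyl} $G$ is the Cayley graph of an acylindrically hyperbolic group $\Gamma$ with respect to any finite generating set.
\end{enumerate}
\end{theorem}

Case \ref{case-hyp} is Benjamini's conjecture for unimodular graphs. It covers regular tessellations of hyperbolic space by compact polytopes and all Cayley graphs of non-elementary hyperbolic groups. Case \ref{case-acyl} goes beyond the conjecture, since these graphs may contain flats. Examples are non-elementary relatively hyperbolic groups, mapping class groups of closed orientable surfaces of genus at least two, and $\operatorname{Out}(F_k)$ for $k\geq2$; see \cite{Osi}.

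Our argument does not cover the nonunimodular case of the conjecture, because \eqref{eqn:mtp} is used in Step 2 of \S\ref{sec:critical} and in \S\ref{sec:other}. Nor does it address the companion conjecture in \cite{Ben} about self-avoiding loops.

\begin{question}
Do conclusions \ref{count}--\ref{intrinsic} hold for hyperbolic transitive graphs that have no unimodular transitive group of automorphisms?
\end{question}

\section{Definitions}\label{sec:defs}

The hypotheses of Theorem \ref{thm:main} are in force until \S\ref{sec:other}. Gromov products always refer to $\rho$, while unqualified distances refer to $d$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Gromov products}

The product $(x|y)_p$ lies in $[0,\rho(p,x)]$ and is $1$-Lipschitz in each variable, for $\rho$ and hence for $d$. We have
\begin{equation}\label{eqn:sum}
(x|q)_p+(x|p)_q=\rho(p,q).
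\end{equation}
We mostly use \eqref{eqn:hyp} in the form
\begin{equation}\label{eqn:swap}
(x|y)_p\leq r\ \text{ and }\ (x|x')_p>r+\delta\quad\Longrightarrow\quad(x'|y)_p\leq r+\delta.
\end{equation}
We also need
\begin{equation}\label{eqn:thin}
(x|x')_p\leq r\ \text{ and }\ (x|x')_{p'}\leq r\quad\Longrightarrow\quad\rho(p,p')\leq|\rho(x,p)-\rho(x,p')|+2r+2\delta.
\end{equation}
This holds because \eqref{eqn:sum} and \eqref{eqn:hyp} give $(p|p')_x\geq\min\{\rho(x,p),\rho(x,p')\}-r-\delta$.

\subsection{Necks, marking sets and blocks}

Translate the path in \ref{axis} so that $v_0=o$. Put $D_0:=\max\{19\delta,S(17\delta)\}$ and fix $\ell>0$ with $D:=\rho(v_0,v_\ell)\geq D_0$. A \defn{neck} is an image under $\Gamma$ of the directed path $N:=(v_0,\dots,v_\ell)$. Its first vertex is its \defn{red end}, its last vertex is its \defn{blue end}, and the others form its \defn{interior}.

Let $P$ be an animal and $\nu\subset P$ a neck with ends $b,t$, in either order. We say that $\nu$ \defn{protrudes} from $P$, with \defn{base} $b$ and \defn{tip} $t$, if no vertex of $\nu\setminus\{b\}$ has a neighbour in $P\setminus\nu$, and
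\[
(x|t)_b\leq2\delta\quad\text{for all }x\in P\setminus\nu.
\]
The inequality also holds for $x=b$. Protrusion passes to any smaller animal that contains $\nu$.

Let $A$ be a coloured animal with a distinguished root vertex. A neck $\nu\subset A$ is a \defn{cut} of $A$ if
\begin{itemize}
\item its red end is coloured red, its blue end blue, and its interior white;
\item its interior vertices have no neighbours in $A\setminus\nu$; and
\item deleting its interior disconnects $A$, leaving the root in the component of the red end.
\end{itemize}
The interior of a cut is a connected component of the set of white vertices, and it determines the cut. Hence it meets no other cut.

Let $M$ be a set of cuts. Deleting their interiors leaves $\#M+1$ components, called \defn{cores}, which are joined by the members of $M$ in the pattern of a tree. A \defn{piece} of $M$ consists of a core together with all members of $M$ that have an end in it. Those whose red end is in the core are the \defn{outlets} of the piece. Unless the core contains the root, there is also exactly one whose blue end is in the core, called the \defn{stem}. We regard the core, stem and outlets as part of the data of a piece.

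Call $M$ \defn{marking} if the stem and outlets of every piece protrude from that piece, with their bases in the core.

Given a piece $P$, let $P^\bullet$ be the coloured animal obtained by recolouring black all of its vertices outside the core. It is rooted at the tip of the stem, or at the root of $A$ if there is no stem. A \defn{block} is a piece $P$ of some marking set of some rooted coloured animal, such that $P^\bullet$ has no nonempty marking set. All these notions are $\Gamma$-invariant.

Let $\BBB_0$ be the set of blocks with no stem and with root $o$, and $\BBB$ the set of blocks with stem $N$. The \defn{weight} $w(B)$ counts the vertices in the core of $B$ and in the interior of its stem, and $\xi(B)$ is the number of outlets. Since the degree of $G$ is finite, $\xi\leq Cw$.

\subsection{The Brownian tree}

Let $\ee$ be the normalised Brownian excursion, and put $d_\ee(s,s')=\ee(s)+\ee(s')-2\min_{[s,s']}\ee$ for $s\leq s'$. The \defn{Brownian continuum random tree} is the metric quotient of $([0,1],d_\ee)$, rooted at the image of $0$ and equipped with the image of Lebesgue measure.

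\section{Intermediate results and structure of the proofs}\label{sec:intermediate}

For each $B\in\BBB_0\cup\BBB$, number the outlets and fix $\gamma(B,i)\in\Gamma$ taking $N$ to the $i$th outlet. A \defn{tree of blocks} is a finite labelled plane tree as in Theorem \ref{thm:structure}(a). To \defn{assemble} it, we move its blocks into position recursively and take their union. The root block is not moved. If a node with label $B$ is moved by $\gamma$, then its $i$th child is moved by $\gamma\,\gamma(B,i)$. Each stem then coincides with an outlet of the parent.

\begin{theorem}\label{thm:free}
Assembly is a bijection from the trees of blocks of total weight $n$ to the coloured animals with $n$ vertices that contain $o$.
\end{theorem}

The neck $N$, with core $\{o\}$ and one outlet, belongs to $\BBB_0$. Call a coloured animal \defn{planted} if this is its root block. Planted animals with $n+1$ vertices correspond to trees of total weight $n$ with all labels in $\BBB$. Let $T_n$ be their number, and put
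\begin{gather*}
F(z)=\sum_n4^na_nz^n,\qquad T(z)=\sum_nT_nz^n,\\
\Phi(z,\tau)=\sum_{B\in\BBB}z^{w(B)}\tau^{\xi(B)},\qquad\Psi(z,\tau)=\sum_{B\in\BBB_0}z^{w(B)}\tau^{\xi(B)}.
\end{gather*}
Theorem \ref{thm:free} gives
\begin{equation}\label{eqn:system}
T(z)=\Phi(z,T(z)),\qquad F(z)=\Psi(z,T(z))\geq zT(z).
\end{equation}
Let $z_c$ be the radius of convergence of $F$. Since $1\leq a_n\leq C^n$, we have $0<z_c\leq\frac14$. Put $\tau_c=T(z_c)$ and $\psi(B)=z_c^{w(B)}\tau_c^{\xi(B)}$.

\begin{theorem}\label{thm:critical}
The number $\tau_c$ is finite, so that $\PP=\psi/\tau_c$ is a probability measure on $\BBB$. Moreover:
\begin{enumerate}[leftmargin=*,label=\textup{$\langle$\Alph*$\rangle$}]
\item\label{aperiodic} the differences of the values of $(\xi,w)$ on $\BBB$ generate $\ZZ^2$;
\item\label{gap} there is $\eps>0$ such that the blocks $B\in\BBB_0\cup\BBB$ with $w(B)=n$ and $\xi(B)\leq\eps n$ have total $\psi$-mass at most $Ce^{-cn}$;
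\item\label{moments} $\EE\xi=1$ and $\EE(\xi^2+w^2)<\infty$;
\item\label{root} $0<\sum_{B\in\BBB_0}\xi(B)\psi(B)<\infty$.
\end{enumerate}
\end{theorem}

These two theorems contain Theorem \ref{thm:structure}. Conclusion \ref{count} will follow from the local limit theorem. For \ref{ambient} and \ref{intrinsic}, we show that each metric is uniformly close to a multiple of the distance in the tree of blocks.

\section{Preparation for the proofs}\label{sec:prep}

\subsection{Chains of necks}

The arguments in this subsection are of a familiar kind: \eqref{eqn:behrstock} is a version of Behrstock's inequality \cite{Beh}, and acylindricity is used to control word geodesics in \cite{MS}. Say that $(p,q)$ \defn{separates} $x$ from $x'$ if $(x|q)_p\leq3\delta$ and $(x'|p)_q\leq3\delta$.

\begin{lemma}\label{lem:separate}
Let $\rho(p,q)\geq D_0$. For every $L$ there is $Q$, depending only on $L$ and the orbit of $(p,q)$, such that if $(p,q)$ separates $x$ from $x'$ and $d(x,x')\leq L$, then $d(x,p)\leq Q$.
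\end{lemma}

\begin{proof}
There are finitely many orbits of pairs $(x,x')$ with $d(x,x')\leq L$. So it is enough to fix $x,x'$ and show that only finitely many pairs in the orbit of $(p,q)$ separate them.

Suppose $(p,q)$ does. Then $(x'|q)_p\geq D_0-3\delta>4\delta$, so \eqref{eqn:swap} gives $(x|x')_p\leq4\delta$. Likewise $(x|x')_q\leq4\delta$. In particular $\rho(x,p)\leq\rho(x,x')+8\delta$, so $\rho(x,p)$ lies in one of finitely many unit intervals.

Let $(p',q')$ be another separating pair in the orbit, with $|\rho(x,p)-\rho(x,p')|\leq1$. From $\rho(x,q)=\rho(x,p)+\rho(p,q)-2(x|q)_p$ we get $|\rho(x,q)-\rho(x,q')|\leq7\delta$. By \eqref{eqn:thin}, both $\rho(p,p')$ and $\rho(q,q')$ are at most $17\delta$. By \ref{acyl} there are finitely many such $(p',q')$.
\end{proof}

Let $\nu_1,\dots,\nu_m$ be necks, let $p_i,q_i$ be the ends of $\nu_i$ in either order, and put $h_i(x)=(x|q_i)_{p_i}=D-(x|p_i)_{q_i}$. These necks form a \defn{chain from $x$ to $y$} if $h_1(x)\leq2\delta$, $h_m(y)\geq D-2\delta$, and for $1\leq i<m$,
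\[
h_{i+1}(p_i),\,h_{i+1}(q_i)\leq2\delta,\qquad h_i(p_{i+1}),\,h_i(q_{i+1})\geq D-2\delta.
\]

\begin{lemma}\label{lem:chain}
There is a function $L\mapsto Q(L)$ with the following property. If $\nu_1,\dots,\nu_m$ is a chain from $x$ to $y$, then $d(x,y)\geq2$. Moreover, for every path $\omega$ from $x$ to $y$ in $G$ there are integer times $0<t_1<\dots<t_m$ such that whenever $1<i<m$ and $t_{i+1}-t_{i-1}\leq L$, all of $\nu_i$ lies within distance $Q(L)$ of $\omega(t_i)$.
\end{lemma}

\begin{proof}
We claim that for every $u\in V$,
\begin{equation}\label{eqn:behrstock}
h_i(u)\leq\tfrac23D\ \Rightarrow\ h_{i+1}(u)\leq3\delta,\qquad
h_{i+1}(u)\geq\tfrac13D\ \Rightarrow\ h_i(u)\geq D-3\delta.
\end{equation}
Reversing the chain exchanges the two implications, so we prove the first. Since $h_i(p_{i+1})\geq D-2\delta>\frac23D+\delta$, \eqref{eqn:swap} gives $(u|p_{i+1})_{p_i}\leq\frac23D+\delta$. Also $\rho(p_i,p_{i+1})\geq h_i(p_{i+1})\geq D-2\delta$. Hence \eqref{eqn:sum} gives $(u|p_i)_{p_{i+1}}\geq\frac13D-3\delta>3\delta$. As $h_{i+1}(p_i)\leq2\delta$, another use of \eqref{eqn:swap} proves the claim.

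By induction, $h_i(x)\leq3\delta$ and $h_i(y)\geq D-3\delta$ for all $i$. Thus $d(x,y)\geq D-6\delta\geq2$.

Let $t_i$ be the first time at which $h_i\circ\omega\geq D/2$. Up to and including that time we have $h_i\circ\omega\leq D/2+1\leq\frac23D$, and hence $h_{i+1}\circ\omega\leq3\delta$. Therefore $t_{i+1}>t_i$. By \eqref{eqn:behrstock}, $(p_i,q_i)$ separates $\omega(t_{i-1})$ from $\omega(t_{i+1})$. The pairs $(p_i,q_i)$ lie in at most two orbits, so Lemma \ref{lem:separate} finishes the proof.
\end{proof}

\subsection{Attaching necks to an animal}

The \defn{hull} $H(A)$ of an animal $A$ is the set of $y\in V$ with $(x|x')_y\leq2\delta$ for some $x,x'\in A$. The next lemma says that a positive fraction of $A$ lies near the outside of its hull. Statements of this kind underlie \cite{MW} and the work on percolation by Hutchcroft \cite{Hut} and by Choi and Seo \cite{CS}. Our proof goes through a coarse form of the linear bound on convex hulls due to Benjamini and Eldan \cite{BE}.

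\begin{lemma}\label{lem:sites}
There are $L_1,c>0$ such that in every animal $A$, at least $c\,\#A$ vertices lie within distance $L_1$ of $V\setminus H(A)$.
\end{lemma}

We call these vertices the \defn{sites} of $A$.

\begin{proof}
Choose a walk $x_0,\dots,x_m$ in $A$ that visits all of $A$, with $m<2\#A$. Write $|x|=\rho(x_0,x)$ and $(x|y)=(x|y)_{x_0}$. Put $\theta=2^{-1/(2\delta)}$ and $\pi(x,y)=\theta^{(x|y)}$, so that \eqref{eqn:hyp} becomes $\pi(x,y)\leq\sqrt2\max\{\pi(x,x'),\pi(x',y)\}$. We use Frink's chain inequality,
\begin{equation}\label{eqn:frink}
\pi(x_i,x_j)\leq2\sum_{i\leq k<j}\pi(x_k,x_{k+1})\quad\text{for }i<j.
\end{equation}
To prove it, remove a term so that the parts of the sum on either side of it are each at most half the total. Apply induction to each nonempty part, and then the inequality for $\pi$ twice.

For an integer $r\geq0$, give each index $i$ with $|x_i|\geq r$ the mass $\theta^{|x_i|-r}\leq1$. These indices form intervals, and the first index of each maximal interval has mass at least $\theta\geq\frac12$. We can therefore divide them into intervals of mass between $\frac12$ and $2$, which we call \emph{arcs of level $r$}. Each index has total mass at most $(1-\theta)^{-1}$ over all levels, so there are at most $C\#A$ arcs. If $i,j$ lie in one arc of level $r$, then \eqref{eqn:frink} and $(x_k|x_{k+1})\geq|x_k|-1$ give $\pi(x_i,x_j)\leq4\theta^{r-1}$. Thus $(x_i|x_j)\geq r-5\delta$.

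Let $y\in H(A)$. By \eqref{eqn:hyp} there is $i$ with $(x_0|x_i)_y\leq3\delta$. Put $r=\lfloor(y|x_i)\rfloor$, so that $|x_i|\geq r$ and $|y|\leq r+4\delta$. Assign $y$ to the arc of level $r$ containing $i$. Two vertices $y,y'$ assigned to the same arc have $(y|y')\geq r-7\delta$, and hence $\rho(y,y')\leq22\delta$. So $H(A)$ is covered by at most $C\#A$ sets of $\rho$-diameter at most $22\delta$.

Fix $k$ with $\rho(v_0,v_{\pm k})\geq S(72\delta)$. For each $y\in V$ choose a translate $(y^-,y,y^+)$ of $(v_{-k},v_0,v_k)$. By \ref{axis} and \eqref{eqn:hyp}, we can choose $y^*\in\{y^-,y^+\}$ with $(x_0|y^*)_y\leq2\delta$. Suppose that $y^*$ and $u^*$ have the same sign and lie in the same set of the cover. Then $(x_0|y^*)_u\leq24\delta$ and $|\rho(y^*,y)-\rho(y^*,u)|\leq22\delta$, so \eqref{eqn:thin} gives $\rho(y,u)\leq72\delta$. The pairs $(y,y^*)$ and $(u,u^*)$ are in the same orbit. By \ref{acyl}, the number of such $u$ for a given $y$ is bounded. Consequently at most $C\#A$ vertices $y$ have $y^*\in H(A)$.

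By nonamenability there is $L_0$, independent of $A$, such that at least $(C+1)\#A$ vertices lie within distance $L_0$ of $A$. At least $\#A$ of them have $y^*\notin H(A)$. With $L_1=L_0+k$, each of these lies within distance $L_0$ of a site. Balls of radius $L_0$ have bounded size, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:attach}
There is $L$ with the following property. Let $U$ be a set of sites of an animal $A$, at mutual distances greater than $L$. Then for $x\in U$ there are animals $Z_x\ni x$ with at most $L$ vertices, and necks $\nu_x\subset Z_x$, such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\nu_x$ is at distance at least $2$ from $A$ and from every $Z_{x'}$ with $x'\neq x$;
\item $\nu_x$ protrudes from $A':=A\cup\bigcup_{x\in U}Z_x$.
\end{enumerate}
For each $x$ we may prescribe whether the base of $\nu_x$ is its red end or its blue end.
\end{lemma}

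\begin{proof}
Let $p,q,t$ lie in this order on a translate of the path $(v_i)$, traversed in either direction. We claim that for $f\in V$,
\begin{equation}\label{eqn:push}
(f|t)_p\leq r,\quad\rho(p,q)>r+3\delta\quad\Longrightarrow\quad d(f,q)\geq2,\quad(f|q')_q\leq2\delta
\end{equation}
for every $q'$ beyond $q$ on the path. Indeed, $(q|t)_p\geq\rho(p,q)-\delta>r+\delta$, so $(f|q)_p\leq r+\delta$ by \eqref{eqn:swap}. Hence $(f|p)_q>2\delta$. This gives $d(f,q)\geq2$, and \eqref{eqn:swap} with $(p|q')_q\leq\delta$ gives the other bound.

Let $b$ be the prescribed end of $N$ and $t$ the other end. Moving along $(v_i)$ from $b$, away from $t$, choose successively vertices $q,p,u$ such that
\[
\rho(q,v)>5\delta\ \text{ for all }v\in N,\qquad\rho(p,q)\geq D_0,\qquad\rho(u,p),\ \rho(u,q)>L_1+6\delta.
\]
These choices do not depend on $A$.

Given $x\in U$, take $y\notin H(A)$ with $d(x,y)\leq L_1$. By \ref{spec}, we can translate the segment $u,\dots,p,\dots,q,\dots,b,\dots,t$ so that $d(y,u)\leq\delta$ and $(x|t)_y\leq\delta$. We keep the same names for the translated vertices. Let $\nu_x$ be the translate of $N$, and let $Z_x$ be the union of the segment and a shortest path $\omega$ from $x$ to $u$. Then $\#Z_x\leq L_2$ for a constant $L_2$. Let $Q$ be given by Lemma \ref{lem:separate} for $(p,q)$ and $L_2$, large enough for both choices of $b$, and put $L=Q+L_2$.

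If $f\in A$, then $(x|f)_y>2\delta$, so $(f|t)_y\leq2\delta$ by \eqref{eqn:swap}. Since $\omega$ has length at most $L_1+\delta$, every $f\in A\cup\omega$ has $(f|t)_u\leq L_1+3\delta$. Two applications of \eqref{eqn:push} give
\[
(f|q)_p\leq2\delta\quad\text{and}\quad(f|t)_q\leq2\delta\qquad\text{for }f\in A\cup\omega.
\]
Now let $f\in Z_{x'}$ with $x'\neq x$. We have $d(x',f)\leq L_2$ and $d(x',p)>Q$, so $(p,q)$ does not separate $x'$ from $f$. As $(x'|q)_p\leq2\delta$, this means that $(f|p)_q>3\delta$. By \eqref{eqn:swap} we again get $(f|t)_q\leq2\delta$.

For both kinds of $f$, apply \eqref{eqn:push} to the triples $q,v,t$ with $v\in\nu_x$. This gives $d(f,\nu_x)\geq2$ and $(f|t)_b\leq2\delta$. The remaining vertices of $A'\setminus\nu_x$ lie on the segment before $b$. For them the conditions for protrusion follow from \ref{axis}.
\end{proof}

If $A$ is coloured, we extend the colouring to $A'$ by giving each $\nu_x$ the colours of a cut and making all other new vertices black.

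\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

\subsection{Maximal marking sets}

The first part of the next lemma is the counterpart of the lemma on unions of marking sets in \cite[\S5.1]{Cli}.

\begin{lemma}\label{lem:maximal}
The union of two marking sets is marking, so every rooted coloured animal $A$ has a largest marking set $M(A)$. A marking set equals $M(A)$ if and only if all its pieces are blocks.
\end{lemma}

\begin{proof}
Let $M$ be marking and let $M'\supset M$ be any set of cuts. Every member of $M'\setminus M$ lies in a single core of $M$, so every piece of $M'$ lies in a piece of $M$. Hence the members of $M$ still protrude from the pieces of $M'$. This proves the first assertion.

Let $P$ be a piece of $M$. The animal $A$ is obtained from $P$ by attaching disjoint, mutually non-adjacent animals at the tips of its stem and outlets. So the cuts of $P^\bullet$ are exactly the cuts of $A$ that lie in the core of $P$. If $M''$ is a set of such cuts, its pieces in $P^\bullet$ have the same vertex sets as the pieces of $M\cup M''$ into which $P$ is divided. It follows that $M'\supset M$ is marking if and only if, for every piece $P$ of $M$, the members of $M'$ in the core of $P$ form a marking set of $P^\bullet$. This proves the second assertion.
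\end{proof}

\subsection{Free assembly}

Take a tree of blocks and move its blocks into position. Form an abstract graph by gluing their induced subgraphs along the shared necks. We claim that the natural map from this graph to $G$ is an isomorphism onto an induced subgraph.

It is enough to show that two vertices $x,y$ that lie in no common block have images at distance at least $2$. Choose blocks containing $x$ and $y$ that are as close as possible in the tree. Let $\nu_1,\dots,\nu_m$ be the necks crossed in going from the first to the second, and name their ends $p_i,q_i$ in the order in which they are met. By minimality $x\notin\nu_1$ and $y\notin\nu_m$. Consecutive necks protrude from a common block, with bases $q_i$ and $p_{i+1}$, and can meet only in their bases. The protrusion inequalities therefore say that the necks form a chain from $x$ to $y$. Lemma \ref{lem:chain} proves the claim.

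So assembly produces a coloured animal $A$ whose size is the total weight. The shared necks form a marking set whose pieces are the given blocks. By Lemma \ref{lem:maximal} this set is $M(A)$. Hence the tree can be recovered from $A$, node by node from the root, and assembly is injective.

Conversely, for any coloured $A\ni o$ the pieces of $M(A)$ are blocks. Starting at the root and undoing the prescribed translations gives a tree of blocks that assembles to $A$.\qed

\section{Proof of Theorem \ref{thm:critical}}\label{sec:critical}

Throughout this section $z\in[z_c/2,z_c)$.

\medskip\noindent
\textsc{Step 1} (\emph{some blocks}). The neck $N$ with core $\{v_\ell\}$ is in $\BBB$, and so is the result of adding the black vertex $v_{\ell+1}$ to its core. These blocks have no outlets, and their weights differ by one.

Next apply Lemmas \ref{lem:sites} and \ref{lem:attach} to a large black animal, attaching one neck by its blue end and $k$ necks by their red ends. Root the result at the tip of the first neck. The attached necks are the only cuts, and they form a marking set. So $\BBB$ contains a block with $\xi=k$ for every $k$. The case $k=1$ gives \ref{aperiodic}. The case $k=2$ and \eqref{eqn:system} give $T(z)\geq cT(z)^2$, so $\tau_c<\infty$. By monotone convergence $\Phi(z_c,\tau_c)=\tau_c$.

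\medskip\noindent
\textsc{Step 2} (\emph{comparison of $F$ and $T$}). Let $f(x,y)$ be $1/n$ times the number of $n$-vertex animals that contain $x$ and have $y$ as a site. By \eqref{eqn:mtp} and Lemma \ref{lem:sites}, at least $ca_n$ animals with $n$ vertices have $o$ as a site.

Colour such an animal arbitrarily, and use Lemma \ref{lem:attach} with $U=\{o\}$ to attach a neck by its blue end. Translating this neck to $N$ gives a planted animal. All changes take place within distance $L$ of $o$, so the map is boundedly many-to-one. Thus $4^na_n\leq C\sum_{j=0}^LT_{n+j}$, and
\begin{equation}\label{eqn:compare}
F(z_c)<\infty,\qquad F'(z)\leq CT'(z).
\end{equation}
Since $F'(z)\geq\Psi_\tau(z,T(z))T'(z)$, we get $\Psi_\tau(z_c,\tau_c)<\infty$. This proves \ref{root}, because the root block $N$ has an outlet.

\medskip\noindent
\textsc{Step 3} (\emph{the gap}). This is a pattern argument; compare \cite{Mad} and the pressure gap in \cite{Cli}. Let $e_n$ count the coloured $n$-vertex animals $A$, rooted at $o$, with $M(A)=\emptyset$. In each of them fix $\lceil cn\rceil$ sites at mutual distances greater than $L$. Given a subset $U$ of these sites, attach necks by their red ends to get $A'$. We claim that
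\[
M(A')=\{\nu_x:x\in U\}.
\]
The set on the right is marking. A cut has no black vertices, so by Lemma \ref{lem:attach}(a) every other cut of $A'$ lies in $A$, and it is then a cut of $A$. Let $M$ be the set of members of $M(A')$ that lie in $A$. Each piece of $M$ in $A$ is contained in a piece of $M(A')$. Hence $M$ is marking for $A$, and so it is empty. This proves the claim.

Thus $A'$ determines the attached necks. If $\#U=k$, then $A'$ has at most $n+Lk$ vertices and arises from at most $C^k$ pairs $(A,U)$. Therefore
\[
e_nz_c^n\binom{\lceil cn\rceil}{k}(z_c^L/C)^k\leq F(z_c).
\]
Summing over $0\leq k\leq\lceil cn\rceil$ with the binomial theorem shows that $e_nz_c^n$ decays exponentially.

Now let $B\in\BBB_0\cup\BBB$ have $w(B)=n$ and $\xi(B)\leq\eps n$, where $\eps\leq1$. Then $B^\bullet$ is counted by $e_j$ for some $j\in[n,n+\ell\eps n+1]$, and $\psi(B)\leq C^{\eps n+1}z_c^j$. To recover $B$ from $B^\bullet$, we need only say whether it has a stem and choose its outlets among at most $Cn$ paths of length $\ell$. So the mass in \ref{gap} is at most
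\[
2C^{\eps n+1}\sum_{k\leq\eps n}\binom{\lceil Cn\rceil}{k}\ \sum_{j\geq n}e_jz_c^j,
\]
with $C$ independent of $\eps$. For small $\eps$ this proves \ref{gap}.

\medskip\noindent
\textsc{Step 4} (\emph{the mean-field bound}). This bound is classical \cite{BFG,TH}. We recall its proof by the tree-graph method of \cite{AN}. Put $\chi(\zeta)=\sum_nna_n\zeta^{n-1}$.

Given an animal $A\ni o$ and $x_1,\dots,x_k\in A$, choose a spanning tree of $A$. The subtree spanned by $o,x_1,\dots,x_k$ is the image of a trivalent tree with $k+1$ labelled leaves, whose $2k-1$ edges map to edge-disjoint, possibly trivial paths. There are $(2k-3)!!$ such trivalent trees. Assign each remaining branch of the spanning tree to a path that it meets. This writes $A$ as a union of $2k-1$ animals $A^i$, each with two marked vertices, such that $\sum_i(\#A^i-1)=\#A-1$. Summing over these animals, starting from the leaves, gives
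\[
\sum_nn^ka_n\zeta^{n-1}\leq(2k-3)!!\,\chi(\zeta)^{2k-1}.
\]
As $(2k-1)!!\leq2^kk!$, it follows that $\sum_nna_n\zeta^{n-1}e^{sn}<\infty$ whenever $0<2s\chi(\zeta)^2<1$. Taking $\zeta=4z$, we conclude that $2\chi(4z)^2\log(z_c/z)\geq1$. Since $F'(z)=4\chi(4z)$, \eqref{eqn:compare} and integration give
\begin{equation}\label{eqn:mean-field}
T'(z)\geq c(z_c-z)^{-1/2},\qquad\tau_c-T(z)\geq c(z_c-z)^{1/2}.
\end{equation}

\medskip\noindent
\textsc{Step 5} (\emph{moments}). All our series have nonnegative coefficients, so we may differentiate \eqref{eqn:system} term by term:
\[
T'(z)=\Phi_z(z,T(z))+\Phi_\tau(z,T(z))\,T'(z).
\]
Hence $\Phi_\tau(z,T(z))\leq1$, and in the limit $\EE\xi=\Phi_\tau(z_c,\tau_c)\leq1$. By \ref{gap}, a moment of $w$ is finite as soon as the same moment of $\xi$ is. So $\Phi_z(z_c,\tau_c)<\infty$, and \eqref{eqn:mean-field} gives
\[
1-\Phi_\tau(z,T(z))=\frac{\Phi_z(z,T(z))}{T'(z)}\leq C(z_c-z)^{1/2}.
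\]
In particular $\EE\xi=1$. Since $\Phi_\tau$ is convex in $\tau$,
\[
\Phi_{\tau\tau}(z,T(z))\,(\tau_c-T(z))\leq\Phi_\tau(z,\tau_c)-\Phi_\tau(z,T(z))\leq C(z_c-z)^{1/2}.
\]
By \eqref{eqn:mean-field}, $\Phi_{\tau\tau}(z,T(z))$ stays bounded as $z\nearrow z_c$. Thus $\EE\xi^2<\infty$, and so $\EE w^2<\infty$. This proves \ref{moments}.\qed

\section{Consequences of criticality}\label{sec:consequences}

We now prove Theorem \ref{thm:main}. Put $\bar w=\EE w$ and $\sigma^2=\operatorname{Var}\xi\in(0,\infty)$. Consider the Galton--Watson tree whose nodes carry independent labels of law $\PP$, a node labelled $B$ having $\xi(B)$ children. Every labelled tree of total weight $n$ has probability $z_c^n/\tau_c$. So conditioning on total weight $n$ gives a uniform planted animal with $n+1$ vertices.

\subsection{Counting}

Let $B_1,B_2,\dots$ be independent with law $\PP$, and put $X_j=\sum_{i\leq j}\xi(B_i)$ and $W_j=\sum_{i\leq j}w(B_i)$. Let $g_k(n)$ be the probability that $k$ independent trees have total weight $n$. For $k\geq1$, the cycle lemma \cite[\S6.1]{Pit} gives
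\begin{equation}\label{eqn:cycle}
g_k(n)=\sum_{j\geq1}\frac kj\,\PP(X_j=j-k,\ W_j=n),
\end{equation}
where the $j$th term accounts for the forests with $j$ nodes. By \ref{aperiodic} and \ref{moments}, the local limit theorem \cite[\S7]{Spi} applies. It says that uniformly in $k$ and $n$,
\begin{equation}\label{eqn:llt}
j\,\PP(X_j=j-k,\ W_j=n)=\varphi\Big(\frac{-k}{\sqrt j},\frac{n-j\bar w}{\sqrt j}\Big)+o(1)\quad\text{as }j\to\infty,
\end{equation}
where $\varphi$ is the centred Gaussian density with the covariance of $(\xi,w)$.

In particular these probabilities are at most $C/j$. If $W_j=n$, then the weight of one half of $B_1,\dots,B_j$ differs from its mean by at least $|n-j\bar w|/2$. Use Chebyshev's inequality on that half and the bound $C/j$ on the other. This yields
\[
\PP(X_j=j-k,\ W_j=n)\leq\frac{C}{j+(n-j\bar w)^2}.
\]
Hence the terms of \eqref{eqn:cycle} with $j\leq n/(2\bar w)$ sum to $O(kn^{-2}\log(n+1))$. For $K\geq1$, the other terms with $|n-j\bar w|>K\sqrt n$ sum to $O(kn^{-3/2}/K)$. The remaining terms form a Riemann sum by \eqref{eqn:llt}. We obtain
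\begin{equation}\label{eqn:forest}
g_k(n)\leq Ckn^{-3/2}\ \text{ for all }k,n\geq1,\qquad g_k(n)\sim k\sqrt{\frac{\bar w}{2\pi\sigma^2}}\,n^{-3/2}\ \text{ for fixed }k\geq 1.
\end{equation}

By Theorem \ref{thm:free},
\[
4^na_nz_c^n=\sum_{B\in\BBB_0}\psi(B)\,g_{\xi(B)}(n-w(B)).
\]
The blocks with $w>n/2$ and $\xi\leq\eps w$ contribute an exponentially small amount, by \ref{gap}. For all other blocks we have $g_\xi(n-w)\leq C\xi n^{-3/2}$. When $w\leq n/2$ this is immediate from \eqref{eqn:forest}. Otherwise $\xi>\eps n/2$, and since $g_\xi(m)=0$ for $m<\xi$, \eqref{eqn:forest} gives $g_\xi(n-w)\leq C\xi^{-1/2}\leq C\xi n^{-3/2}$. By \ref{root} and dominated convergence,
\begin{equation}\label{eqn:asymptotic}
n^{3/2}a_n(4z_c)^n\longrightarrow\sqrt{\frac{\bar w}{2\pi\sigma^2}}\sum_{B\in\BBB_0}\xi(B)\psi(B).
\end{equation}
This is \ref{count}, with $\lambda=1/(4z_c)$.

Now colour $A_n$ uniformly. Fix $B\in\BBB_0$, an outlet $i$, and finite labelled trees $\ttt_j$ for the outlets $j\neq i$. By \eqref{eqn:forest} and \eqref{eqn:asymptotic}, the probability that $A_n$ has this root block and these subtrees tends to
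\[
\psi(B)\prod_{j\neq i}\PP(\ttt_j)\Big/\sum_{B'\in\BBB_0}\xi(B')\psi(B').
\]
These limits sum to $1$, since a critical tree is almost surely finite. Any finitely many of these events are disjoint for large $n$. On each of them, $A_n$ is a translate of a uniform planted animal with a fixed number of further vertices attached at its root. So it suffices to prove \ref{ambient} and \ref{intrinsic} for planted animals.

\subsection{The tree of blocks}

Let $\ttt$ be the labelled tree conditioned on total weight $n$. List its nodes in depth-first order as $\alpha_1,\dots,\alpha_J$. Write $|\alpha|$ for the generation of $\alpha$, and $\xi_\alpha,w_\alpha$ for the values of $\xi,w$ on its label. Write $\beta\prec\alpha$ if $\beta$ is a strict ancestor of $\alpha$. From now on, $o(\cdot)$ is meant in probability and uniformly over all nodes and indices.

\begin{lemma}\label{lem:empirical}
In probability, $J/n\to1/\bar w$, and the empirical law and empirical second moment of the $\xi_\alpha$ converge to those of $\xi$. Moreover, $\max_\alpha w_\alpha=o(\sqrt n)$ and $\sum_{i\leq k}w_{\alpha_i}=k\bar w+o(n)$.
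\end{lemma}

\begin{proof}
The estimates before \eqref{eqn:forest} show that $(n-J\bar w)/\sqrt n$ is tight. So it suffices to treat the values $J=j$ with $|n-j\bar w|\leq K\sqrt n$, for fixed $K$.

Strengthen the last assertion to cover all cyclic intervals of indices. Fix a tolerance, and let $E_j$ be the set of sequences of $j$ labels that violate one of the assertions about labels by more than this tolerance. This set is invariant under cyclic shifts. By the cycle lemma, its contribution to $g_1(n)$ is $j^{-1}\PP(E_j,\ X_j=j-1,\ W_j=n)$.

On $E_j$, one of the two halves of the sequence violates the corresponding assertion with a smaller tolerance. For independent labels this has probability tending to $0$, by the law of large numbers and \ref{moments}. The bound $C/j$ for the other half then makes the contribution $o(j^{-2})$. Summing over the $O(\sqrt n)$ values of $j$ and dividing by $g_1(n)$ proves the lemma.
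\end{proof}

For $\beta\prec\alpha$, let $i_\beta$ be the index of the child of $\beta$ that leads to $\alpha$. Put $\mathcal R(\alpha)=\sum_{\beta\prec\alpha}(\xi_\beta-i_\beta)$; this is the depth-first, or {\L}ukasiewicz, walk. We use the following result of Broutin and Marckert \cite[Theorems 1 and 3]{BM}.

\begin{quote}
Take uniform plane trees with $J\to\infty$ nodes and a prescribed number of nodes of each out-degree. Suppose the empirical out-degree laws converge, along with their second moments, to a law of mean $1$ and variance $\sigma^2\in(0,\infty)$, and the largest out-degree is $o(\sqrt J)$. Then, in distribution for the uniform norm in $s\in(0,1]$,
\begin{equation}\label{eqn:BM}
J^{-1/2}\big(|\alpha_{\lceil Js\rceil}|,\ \mathcal R(\alpha_{\lceil Js\rceil})\big)\longrightarrow\big(\tfrac2\sigma\ee(s),\ \sigma\ee(s)\big).
\end{equation}
\end{quote}

Given the multiset of its labels, the shape of $\ttt$ is uniform among the plane trees with the corresponding out-degrees. So by Lemma \ref{lem:empirical} and $\xi\leq Cw$, \eqref{eqn:BM} holds for $\ttt$. In particular $\max|\alpha|/\sqrt n$ is tight and $\mathcal R(\alpha)=\frac{\sigma^2}2|\alpha|+o(\sqrt n)$. The law of the shape is invariant under reflection, so the same estimate holds for $\sum_{\beta\prec\alpha}(i_\beta-1)$. Adding the two gives
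\begin{equation}\label{eqn:degrees}
\sum_{\beta\prec\alpha}(\xi_\beta-1)=\sigma^2|\alpha|+o(\sqrt n).
\end{equation}

Next we average along ancestral lines, in the manner of \cite{MM,PSW}. A \defn{step} is a pair $(B,i)$ with $B\in\BBB$ and $1\leq i\leq\xi(B)$. Since $\EE\xi=1$, the formula $\hat\PP(B,i)=\PP(B)$ defines a probability measure on steps, and $\hat\EE w=\EE(\xi w)<\infty$. We also write $\hat\PP$ for its products.

The line from the root to $\alpha$ is a sequence of $|\alpha|$ steps. Given $m$, group them from the root into \defn{segments} of $m$ steps. For a function $f\geq0$ of $m$ steps, let $S_f(\alpha)$ be the sum of $f$ over the complete segments.

\begin{lemma}\label{lem:lines}
If $f$ has an exponential moment under $\hat\PP$, then $S_f(\alpha)=m^{-1}(\hat\EE f)|\alpha|+o(\sqrt n)$. Moreover, there are numbers $\theta_K$ tending to $0$ as $K\to\infty$ such that for each large $K$,
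\begin{equation}\label{eqn:large}
\sum_{\beta\prec\alpha}w_\beta\one_{\{w_\beta>K\}}\leq\theta_K|\alpha|+o(\sqrt n).
\end{equation}
\end{lemma}

\begin{proof}
In the unconditioned tree, the expected number of nodes of generation $h$ whose sequence of steps lies in a given set equals the $\hat\PP$-probability of that set. By Bernstein's inequality, the probability that $S_f(\alpha)$ differs from $m^{-1}(\hat\EE f)|\alpha|$ by more than $n^{2/5}$ for some node with $|\alpha|\leq n^{3/5}$ is therefore at most $Cn\exp(-cn^{1/5})$. This still tends to $0$ after division by $g_1(n)$, which proves the first claim.

For $K\geq2/\eps$ we have
\[
w\one_{\{w>K\}}\leq w\one_{\{w>K,\ \xi\leq\eps w\}}+\tfrac2\eps(\xi-1)\one_{\{\xi>\eps K\}}.
\]
The first term on the right has an exponential moment by \ref{gap}, so the first claim applies to it. For the second term, apply the first claim to $(\xi-1)\one_{\{\xi\leq\eps K\}}$ and subtract the result from \eqref{eqn:degrees}, noting that $\hat\EE(\xi-1)=\sigma^2$. This gives \eqref{eqn:large}, with $\theta_K$ the $\hat\PP$-mean of the right side above.
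\end{proof}

\subsection{Distances}

Let $A$ be the planted animal assembled from $\ttt$, and let $d_\ttt$ be the graph distance in $\ttt$. Say that a vertex \defn{belongs to} $\alpha$ if it lies in the core of that block or in the interior of its stem.

\begin{proposition}\label{prop:distances}
There are $\Lambda,\Lambda'\in[1,\infty)$ such that, uniformly over vertices $x,y$ belonging to nodes $\alpha,\alpha'$,
\[
d(x,y)=\Lambda\,d_\ttt(\alpha,\alpha')+o(\sqrt n),\qquad d_A(x,y)=\Lambda'd_\ttt(\alpha,\alpha')+o(\sqrt n).
\]
\end{proposition}

\begin{proof}
Since $\max_\alpha w_\alpha=o(\sqrt n)$, we may move $x$ and $y$ within their blocks, and we assume that they lie in the cores. Let $\beta$ be the last common ancestor of $\alpha$ and $\alpha'$.

For steps $(B_1,i_1),\dots,(B_m,i_m)$ put
\[
Y_m=d\big(o,\ \gamma(B_1,i_1)\cdots\gamma(B_m,i_m)\,o\big).
\]
This is the distance between the red ends of the first and last of the $m+1$ necks along these steps. It is subadditive and at most $\sum_jw(B_j)$. By Lemma \ref{lem:chain} it is at least $m$. By Kingman's theorem there is $\Lambda\in[1,\infty)$ such that $Y_m/m\to\Lambda$ in $L^1(\hat\PP)$.

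\emph{Upper bound.} Fix $m$ and $K$. Let $f=Y_m$ if all $m$ weights are at most $K$, and $f=0$ otherwise. Apply the triangle inequality along the lines from $\beta$ to $\alpha$ and from $\beta$ to $\alpha'$. Each line consists of complete segments and at most two partial ones. A complete or partial segment that contains a weight above $K$ contributes at most $m$ times the sum of its weights above $K$. Any other segment contributes $f$ if it is complete, and at most $mK$ if it is partial. Lemma \ref{lem:lines} gives
\[
d(x,y)\leq m^{-1}(\hat\EE Y_m)\,d_\ttt(\alpha,\alpha')+2m\theta_K\max_i|\alpha_i|+o(\sqrt n).
\]
Since the height of $\ttt$ divided by $\sqrt n$ is tight, the upper bound follows by choosing first $m$ and then $K$ large.

\emph{Lower bound.} Fix a small $\eta>0$ and a large $m$. Put $r=\lceil\eta m\rceil<m/2$, $L=2\Lambda/\eta$ and $Q=Q(L)$. For a segment, let $W^*$ be the total weight of its first $r$ and last $r$ steps, and define the bounded function
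\[
f=\min\big\{\Lambda m,\ (Y_m-W^*-2Q)^+\big\}.
\]
The necks crossed between $\alpha$ and $\alpha'$ form a chain from $x$ to $y$. Apply Lemma \ref{lem:chain} to a shortest path from $x$ to $y$ in $G$. Consider a segment all of whose $m+1$ necks are in the chain, and renumber their times as $t_0<\dots<t_m$. We claim that $t_m-t_0\geq f$.

If $t_{i+1}-t_{i-1}>L$ for all $1\leq i\leq r$, or for all $m-r\leq i<m$, then $t_m-t_0\geq rL/2\geq\Lambda m$. Otherwise, between the times $t_0$ and $t_m$, the path passes within $Q$ of the red ends of two necks with indices $i\leq r$ and $i'\geq m-r$. Those ends are at distance at least $Y_m-W^*$. This proves the claim.

The time intervals of different segments do not overlap. Summing the claim and using Lemma \ref{lem:lines} gives
\[
d(x,y)\geq m^{-1}(\hat\EE f)\,d_\ttt(\alpha,\alpha')-o(\sqrt n).
\]
As $m\to\infty$ we have $m^{-1}\hat\EE f\to(\Lambda-2\eta\hat\EE w)^+$. Since $\eta$ is arbitrary, this gives the lower bound.

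\emph{The intrinsic metric.} Let $Y'(B,i)\in[1,w(B)]$ be the intrinsic distance in $B$ from $o$ to the base of the $i$th outlet, and put $\Lambda'=\hat\EE Y'$. A path in $A$ must cross every cut between its endpoints. So up to $o(\sqrt n)$, the distance $d_A(x,y)$ is the sum of $Y'$ along the two lines from $\beta$. Apply Lemma \ref{lem:lines} to $Y'\one_{\{w\leq K\}}$, bound the rest by \eqref{eqn:large}, and let $K\to\infty$.
\end{proof}

To finish, list the $n$ vertices of $A\setminus\{o\}$ node by node in depth-first order. Let $x(s)$ be the vertex with index $\lceil ns\rceil$, and put $x(0)=o$. By Lemma \ref{lem:empirical}, for $s>0$ the vertex $x(s)$ belongs to a node with index $Js+o(n)$. In any plane tree, for $i\leq j$,
\[
\Big|\,d_\ttt(\alpha_i,\alpha_j)-|\alpha_i|-|\alpha_j|+2\min_{i\leq k\leq j}|\alpha_k|\,\Big|\leq2.
\]
Put $\kappa=2\Lambda/(\sigma\sqrt{\bar w})$ and $\kappa'=2\Lambda'/(\sigma\sqrt{\bar w})$. Then \eqref{eqn:BM} and Proposition \ref{prop:distances} give
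\[
\Big(\frac{d(x(s),x(s'))}{\kappa\sqrt n},\ \frac{d_A(x(s),x(s'))}{\kappa'\sqrt n}\Big)\longrightarrow\big(d_\ee(s,s'),\,d_\ee(s,s')\big)
\]
in distribution for the uniform norm on $[0,1]^2$.

By Skorokhod's theorem we may take this convergence to be almost sure. Match $x(s)$ with the image of $s$ in the Brownian tree. This correspondence matches the roots and has distortion tending to $0$. Lebesgue measure on $[0,1]$ couples the two measures along it, up to the mass $1/(n+1)$ of $o$. This proves \ref{ambient} and \ref{intrinsic}, and completes the proof of Theorem \ref{thm:main}.\qed

\section{Proofs of other results}\label{sec:other}

It remains to prove Theorem \ref{thm:examples}. In both cases we use an isometric action of $\Gamma$ on a geodesic hyperbolic space $X$ that has independent loxodromic elements, meaning elements with disjoint pairs of fixed points at infinity.

\subsection{Hyperbolic graphs}

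Take $X=G$ and $\rho=d$. Any bi-infinite geodesic satisfies \ref{axis}, and \ref{acyl} holds by local finiteness.

By Gromov's classification of actions (see \cite[\S3]{CCMT}), if $\Gamma$ does not contain two independent loxodromics, then its orbits are bounded, or they are quasi-lines, or it fixes a boundary point $\zeta$. Nonamenability excludes the first two possibilities.

Suppose $\Gamma$ fixes $\zeta$. Put $f_k(x,y)=1$ if $y$ is the $k$th vertex of some geodesic ray from $x$ to $\zeta$, and $f_k(x,y)=0$ otherwise. Such rays stay uniformly close, so $\sum_yf_k(x,y)\leq C$. By \eqref{eqn:mtp}, also $\sum_xf_k(x,y)\leq C$. By thinness of triangles, all rays to $\zeta$ from a ball of radius $r\geq1$ pass within distance $C$ of a single vertex before time $Cr$. So the ball has $O(r)$ vertices, which contradicts nonamenability.

Hence $\Gamma$ has two independent loxodromics, and therefore infinitely many pairwise independent ones.

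\subsection{Acylindrically hyperbolic groups}

By definition and \cite[Theorem 1.1]{Osi}, $\Gamma$ acts acylindrically on a geodesic hyperbolic space $X$ with infinitely many independent loxodromics. In particular it contains a nonabelian free group, so $G$ is nonamenable. Fix $x_0\in X$ and let $\rho(g,h)$ be the distance from $gx_0$ to $hx_0$, rescaled so that $\rho\leq d$. Then \eqref{eqn:hyp} holds, and \ref{acyl} is immediate from acylindricity.

For \ref{axis}, let $g$ be loxodromic. Consider the subgraph of $G$ induced by the $\langle g\rangle$-translates of a path from the identity to $g$. It is connected and locally finite, and $\langle g\rangle$ acts on it freely with finitely many orbits. So it is quasi-isometric to $\ZZ$ and contains a bi-infinite geodesic $(v_i)$ for its own metric. This geodesic is an induced path of $G$, and $(v_ix_0)$ is a quasi-geodesic in $X$. The Morse lemma gives \ref{axis} once $\delta$ is large enough.

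\subsection{Specification}

In both cases \ref{spec} follows from a standard ping-pong argument; compare the extension lemma of \cite{Yan}. By transitivity we may assume $y=u=o$. Let $\delta_0$ be a constant for which \eqref{eqn:hyp} holds. Taking high powers of three independent loxodromics, we find $K$ and $\gamma_1,\gamma_2,\gamma_3\in\Gamma$ such that for $i\neq j$,
\[
(\gamma_io|\gamma_jo)_o\leq K,\qquad(\gamma_i^{-1}o|\gamma_j^{-1}o)_o\leq K,\qquad\rho(o,\gamma_io)>2K+3\delta_0.
\]
Let $x,t\in V$. By \eqref{eqn:hyp}, at most one $i$ has $(x|\gamma_io)_o>K+\delta_0$, and at most one has $(t|\gamma_i^{-1}o)_o>K+\delta_0$. Let $\gamma=\gamma_i$ for a remaining index. By \eqref{eqn:sum},
\[
(\gamma o|\gamma t)_o=\rho(o,\gamma o)-(t|\gamma^{-1}o)_o>K+2\delta_0,
\]
so \eqref{eqn:swap} gives $(x|\gamma t)_o\leq K+2\delta_0$. Thus \ref{spec} holds for every $\delta$ that exceeds $K+2\delta_0$ and the three distances $d(o,\gamma_io)$. This completes the proof of Theorem \ref{thm:examples}.\qed

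\begin{thebibliography}{CCMT15}

\bibitem[Ald93]{Ald} D. Aldous, \emph{The continuum random tree III}, Ann. Probab. \textbf{21} (1993).

\bibitem[AN84]{AN} M. Aizenman and C. M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Statist. Phys. \textbf{36} (1984).

\bibitem[BE12]{BE} I. Benjamini and R. Eldan, \emph{Convex hulls in the hyperbolic space}, Geom. Dedicata \textbf{160} (2012).

\bibitem[Beh06]{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).

\bibitem[Ben16]{Ben} I. Benjamini, \emph{Self avoiding walk on the seven regular triangulation}, arXiv:1612.04169.

\bibitem[Ber88]{Ber} A. Bertrand, \emph{Specification, synchronisation, average length}, Coding theory and applications (Cachan, 1986), Lecture Notes in Comput. Sci., vol. 311, Springer, 1988.

\bibitem[BFG86]{BFG} A. Bovier, J. Fr\"ohlich, and U. Glaus, \emph{Branched polymers and dimensional reduction}, Critical phenomena, random systems, gauge theories (Les Houches, 1984), North-Holland, 1986.

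\bibitem[BM14]{BM} N. Broutin and J.-F. Marckert, \emph{Asymptotics of trees with a prescribed degree sequence and applications}, Random Structures Algorithms \textbf{44} (2014).

\bibitem[CCMT15]{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod, and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[Cli18]{Cli} V. Climenhaga, \emph{Specification and towers in shift spaces}, Comm. Math. Phys. \textbf{364} (2018), arXiv:1502.00931.

\bibitem[CM17]{CM} X. Chen and G. Miermont, \emph{Long Brownian bridges in hyperbolic spaces converge to Brownian trees}, Electron. J. Probab. \textbf{22} (2017).

\bibitem[CS25]{CS} I. Choi and D. Seo, \emph{Percolation in acylindrically hyperbolic groups}, preprint, 2025.

\bibitem[DS98]{DS} E. Derbez and G. Slade, \emph{The scaling limit of lattice trees in high dimensions}, Comm. Math. Phys. \textbf{193} (1998).

\bibitem[HS90]{HS90} T. Hara and G. Slade, \emph{On the upper critical dimension of lattice trees and lattice animals}, J. Statist. Phys. \textbf{59} (1990).

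\bibitem[HS92]{HS92} T. Hara and G. Slade, \emph{The number and size of branched polymers in high dimensions}, J. Statist. Phys. \textbf{67} (1992).

\bibitem[Hut19]{Hut} T. Hutchcroft, \emph{Percolation on hyperbolic graphs}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem[Mad99]{Mad} N. Madras, \emph{A pattern theorem for lattice clusters}, Ann. Comb. \textbf{3} (1999).

\bibitem[MM03]{MM} J.-F. Marckert and A. Mokkadem, \emph{The depth first processes of Galton--Watson trees converge to the same Brownian excursion}, Ann. Probab. \textbf{31} (2003).

\bibitem[MS20]{MS} P. Mathieu and A. Sisto, \emph{Deviation inequalities for random walks}, Duke Math. J. \textbf{169} (2020).

\bibitem[MW10]{MW} N. Madras and C. C. Wu, \emph{Trees, animals, and percolation on hyperbolic lattices}, Electron. J. Probab. \textbf{15} (2010).

\bibitem[Osi16]{Osi} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

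\bibitem[Pit06]{Pit} J. Pitman, \emph{Combinatorial stochastic processes}, Lecture Notes in Math., vol. 1875, Springer, 2006.

\bibitem[PSW16]{PSW} K. Panagiotou, B. Stufler, and K. Weller, \emph{Scaling limits of random graphs from subcritical classes}, Ann. Probab. \textbf{44} (2016).

\bibitem[Spi76]{Spi} F. Spitzer, \emph{Principles of random walk}, second ed., Springer, 1976.

\bibitem[TH87]{TH} H. Tasaki and T. Hara, \emph{Critical behavior in a system of branched polymers}, Progr. Theoret. Phys. Suppl. \textbf{92} (1987).

\bibitem[Yan19]{Yan} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
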